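# Characterization of the local Langlands correspondence for $GL(n)$ by twists of degree $n/4\le m\le n/2$, $p$ odd

Claude

*Autonomous unpublished manuscript*

## Introduction

Fix a finite extension $F$ of $\mathbb Q_p$ and a non-trivial additive character $\psi$ of $F$. Write $\mathcal A_0(n,F)$ for the set of classes of supercuspidal representations of $GL(n,F)$, and $\mathcal G_0(n,F)$ for the set of classes of irreducible $n$-dimensional representations of the Weil group $W_F$. The local Langlands correspondence is a family of bijections $\pi\mapsto\sigma(\pi)$ between these sets, extending class field theory, such that
$$\epsilon(s,\pi\times\pi',\psi)=\epsilon(s,\sigma(\pi)\otimes\sigma(\pi'),\psi),\qquad \pi\in\mathcal A_0(n,F),\ \pi'\in\mathcal A_0(m,F).\tag{0.1}$$
Harris [H, Theorem 3.2] proved (0.1) for $n$ and $m$ prime to $p$, and concluded that for $n<p$ no other bijection has this property. The restrictions on $p$ were removed by Harris and Taylor [HT] and by Henniart [He2].

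One may still ask how much of (0.1) is needed for uniqueness. Henniart [He1] used all $m\le n-1$. Jacquet's conjecture, proved by Chai [Ch] and by Jacquet and Liu [JL], reduces this to all $m\le n/2$. Adrian [A], following [ALST], showed that the upper limit cannot be lowered when $p>n$. Shorter lists of twists are known for special families of supercuspidals [NZ, AHL].

Our main theorem (Theorem 4.3) determines which of the degrees $m\le n/2$ are needed.

> *Let $p$ be odd, $n\ge2$, and $S\subset\{1,\dots,[n/2]\}$. The identities (0.1) with $m\in S$ characterize the correspondence in degree $n$ if and only if $S$ contains every integer $m$ with $n/4\le m\le n/2$.*

Thus all degrees below $n/4$ can be discarded at once, and no other degree can be discarded. No relation between $p$ and $n$ is assumed, and there is no condition on depth or on the size of the residue field.

For $p=2$ the result is incomplete. Every degree in $[n/4,n/2]$ is still needed, but we prove sufficiency only for $n/6<m\le n/2$, and for $n/18<m\le n/2$ when the residue field is $\mathbb F_2$ (Theorem 5.1).

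The theorem does not follow from multiplicativity. Indeed, it fails for generic representations. Let $\sigma_0$ be irreducible of dimension $d\le n/2$ and let $\chi$ be unramified. The local factors of $\sigma_0\otimes(\chi\oplus\chi^{-1})$ against irreducible twists of dimension other than $d$ do not depend on $\chi$.

The proof takes place mostly on the Galois side. In §1, twists by tame representations recover most of the missing epsilon factors up to sign. The signs are the main difficulty. Since they disappear modulo $2$, Moss's modular converse theorem [M2] reduces them to a single quadratic character. That character is eliminated in §2. There we put affine coordinates on the balls of Heiermann's ultrametric space [Hei], and we show by counting, using the higher ramification theorem of Bushnell and Henniart [BH2], that every coordinate is attained by a representation of small dimension. The remaining factors are Gauss sums over finite fields, which are treated in §3 and the Appendix.

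Several ideas are borrowed. Lemma 2.1 is a form of the known description of the refined Swan conductor by local constants, due to Deligne–Henniart, Henniart and T. Saito. Counting in a division algebra, as in Lemma 2.3, goes back to Koch. Yun used Deligne's estimates for a converse theorem in the appendix to [NZ]. Tame versions of the formula in Lemma 4.1 appear in [A] and [AS].

## Notation

All extensions of $F$ lie in a fixed algebraic closure $\bar F$, with residue field $\bar k$. For $K/F$ finite we use the customary symbols $\mathcal O_K$, $\mathfrak p_K$, $k_K$, $q_K=|k_K|$ and $U^i_K=1+\mathfrak p_K^i$, and we put $\psi_K=\psi\circ Tr_{K/F}$.

Representations of $W_K$ are smooth, semisimple and finite-dimensional. Characters of $W_K$ are identified with characters of $K^\times$. We write $V_K$ for restriction to $W_K$, $Ind_{K/F}$ for induction, and $\check V$ for the contragredient. A representation is **tame** if it is trivial on wild inertia.

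The symbol $\epsilon(V)$ stands for the function $s\mapsto\epsilon(s,V,\psi_K)$, formed with the self-dual measure. It is inductive on virtual representations of dimension zero.

Let $P\subset W_F$ be the wild inertia group and $\mathcal P$ the set of classes of its irreducible representations. Their dimensions are powers of $p$. For $r>0$, let $G^r\subset P$ be the ramification group in the upper numbering, and let $G^{r+}$ be the closure of $\bigcup_{r'>r}G^{r'}$.

For $n\ge2$ we put
$$S_n=\{m\in\mathbb Z: n/4\le m\le n/2\},\qquad S_n^+=S_n\cup\{m\in\mathbb Z:1\le m\le n/6\}.$$
Every integer of the form $n/2h$, with $h$ a positive integer, belongs to $S_n^+$.

## 1. Twisting by tame representations.

Let $\sigma_1,\sigma_2\in\mathcal G_0(n,F)$, $n\ge2$, and set
$$\delta(\tau)=\epsilon(\sigma_1\otimes\tau)/\epsilon(\sigma_2\otimes\tau).$$
We call $\sigma_1$ and $\sigma_2$ **$S$-equivalent** if $\delta(\tau)=1$ for every irreducible $\tau$ with $\dim\tau\in S$. When $\dim\tau<n$ the $L$-factors are trivial, so epsilon and gamma factors coincide. By (0.1), Jacquet's conjecture takes the following form.

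**Theorem 1.1** ([Ch], [JL], with [JNS] for central characters). *If $\delta(\tau)=1$ for all irreducible $\tau$ of dimension at most $n/2$, then $\sigma_1\cong\sigma_2$.*

We recall three more facts.

**(1.2)** [BH1, §1] The stabilizer in $W_F$ of $\alpha\in\mathcal P$ is $W_E$ for a finite tame extension $E/F$, and $\alpha$ extends to a representation $\rho$ of $W_E$. The map $\zeta\mapsto Ind_{E/F}(\rho\otimes\zeta)$ is a bijection from the irreducible tame representations of $W_E$ to the irreducible representations of $W_F$ containing $\alpha$. The image of $\zeta$ contains $\alpha$ with multiplicity $\dim\zeta$. Its dimension is $d(\alpha)\dim\zeta$, where
$$d(\alpha)=[E:F]\dim\alpha .$$

The irreducible tame representations of dimension $j$ are induced from regular tame characters of the unramified extension of degree $j$. They exist with any prescribed tame determinant. Indeed, with $q=q_E$, a character of $\mathbb F_q^\times$ has $\sum_{0\le i<j}q^i$ extensions to $\mathbb F_{q^j}^\times$, and at most $\sum_{0<i<j}(q^i-1)$ of them are not regular.

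**(1.3)** [DH, 4.6] Suppose wild inertia has no invariants in a representation $V$ of $W_K$. There is a unique $c(V)\in K^\times/U^1_K$ such that
$$\epsilon(V\otimes\zeta)=\det\zeta(c(V))^{-1}\epsilon(V)^{\dim\zeta}\quad\text{for all tame }\zeta.$$
If $V=\chi$ is a character that is non-trivial on $U_K^i$ and trivial on $U_K^{i+1}$, with $i\ge1$, then $\chi(1+x)=\psi_K(c(\chi)x)$ for $x\in\mathfrak p_K^i$.

It follows formally that $c$ is multiplicative in direct sums and that $c(V\otimes\zeta)=c(V)^{\dim\zeta}$ for tame $\zeta$. By inductivity, $c$ is unchanged by restriction to a tame extension.

**(1.4)** Call $c\in K$ a **parameter** of a character $\chi$ of $K^\times$ if $\chi(\exp x)=\psi_K(cx)$ for $x\in p^2\mathcal O_K$. Every $c$ is the parameter of some character. Every character has a parameter, unique up to a bounded error. Parameters add when characters are multiplied, and they are preserved by composition with norms. By [D1, 4.16], for fixed $V$ and sufficiently large $|c|$,
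$$\epsilon(V\otimes\chi)=\det V(c)^{-1}\epsilon(\chi)^{\dim V}.$$

Suppose $K=F(\beta)$ and $\chi$ has parameter $a\beta$, with $a\in F$ and $|a|$ large. Then the conjugates of $\chi$ are distinct over the Galois closure of $K$, so $Ind_{K/F}\chi$ is irreducible.

**Lemma 1.5.** *If $\sigma_1$ and $\sigma_2$ are $S_n$-equivalent, then $\det\sigma_1=\det\sigma_2$.*

*Proof.* Put $\omega=\det\sigma_2/\det\sigma_1$. Take $m\in S_n$ and a uniformizer $\varpi$ of $F$. Choose $K/F$ totally ramified of degree $m$, with a uniformizer $\varpi_K$ of norm $\varpi$. If $\chi$ has parameter $\varpi^{-j}\varpi_K$, then (1.4) gives
$$1=\delta(Ind_{K/F}\chi)=\omega(\varpi)^{1-jm}$$
for all large $j$. Hence $\omega(\varpi)=1$ for every uniformizer $\varpi$. ∎

**Lemma 1.6.** *Suppose $\sigma_1$ and $\sigma_2$ are $S_n$-equivalent. Let $\alpha\in\mathcal P$ satisfy $d(\alpha)\le n/2$, and assume that $\check\alpha$ occurs in neither $\sigma_i$. There is a sign $\delta_\alpha=\pm1$ such that $\delta(\tau)=\delta_\alpha^t$ whenever $\tau$ is irreducible and contains $\alpha$ with multiplicity $t\ge1$. If $d(\alpha)\in S_n^+$, then $\delta_\alpha=1$.*

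*Proof.* Use the notation of (1.2), and put $d=d(\alpha)$ and $\delta_\alpha=\delta(Ind_{E/F}\rho)$. Applying (1.3) to $\sigma_{i,E}\otimes\rho$, we obtain $c_\alpha\in E^\times/U^1_E$ such that
$$\delta(Ind_{E/F}(\rho\otimes\zeta))=\delta_\alpha^{\dim\zeta}\det\zeta(c_\alpha).$$
Let $j=[n/2d]$, so that $jd\in S_n$. Irreducible tame $\zeta$ of dimension $j$ have arbitrary tame determinant. Hence $c_\alpha=1$ and $\delta_\alpha^j=1$.

If $d\le n/6$, then $j\ge3$ and $n/2<(j+1)d\le2(j-1)d$. Thus $(j-1)d\in S_n$ as well, and $\delta_\alpha=1$. Otherwise $j\le2$, so $\delta_\alpha=\pm1$. If $d\in S_n$, then $\delta_\alpha=1$ by hypothesis. ∎

## 2. Representations of the wild inertia group.

By Clifford's theorem, the restrictions of two elements of $\mathcal P$ to $G^r$ are either disjoint or proportional. Hence
$$\Delta(\alpha,\beta)=\inf\{r>0:Hom_{G^r}(\alpha,\beta)\ne0\}$$
is a $W_F$-invariant ultrametric on $\mathcal P$. The restrictions are proportional on $G^r$ exactly when $r>\Delta(\alpha,\beta)$, and on $G^{r+}$ exactly when $r\ge\Delta(\alpha,\beta)$.

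By a **ball of radius $r>0$** we mean a set $\{\beta:\Delta(\alpha,\beta)\le r\}$ that contains two elements at distance exactly $r$.

Let $T$ be the quotient of $\bar F^\times$ by its group of principal units. It is uniquely $p$-divisible, and $P$ acts trivially on it. For $K/F$ tame, the group $T_K$ of $W_K$-invariants consists of the $p$-power roots of elements of $K^\times/U^1_K$.

The elements of $T$ of a given valuation, together with $0$, form a one-dimensional $\bar k$-vector space with a semilinear action of $W_F$. We call such a space a **line**. Multiplication by an element of $T$ is an additive bijection between lines, and so is raising to the power $p^i$ for $i\in\mathbb Z$.

Let $X_r$ be the character group of $G^r/G^{r+}$. Recall that this quotient is central in $P/G^{r+}$.

**Lemma 2.1.** *Each non-trivial $X_r$ admits an injective, $W_F$-equivariant homomorphism $z$ into a line, with the following property. If $K/F$ is tame and $V$ is a representation of $W_K$ with $V^P=0$, then*
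$$c(V)=\prod_{r>0}\ \prod_{1\ne\phi\in X_r}z(\phi)^{\dim Hom_{G^r}(\phi,V)}.$$

*Proof.* A non-trivial $\phi\in X_r$ extends to a character $\chi$ of $W_L$, for some finite $L/F$ with $W_L\supset G^r$. Define $z(\phi)$ to be the class of $c(\chi)$ in $T$, and put $z(1)=0$.

The group $G^r$ is a ramification group of $W_L$, and it maps onto the last unit group $U_L^i$ on which $\chi$ is non-trivial. So for fixed $L$ the element $z(\phi)$ depends only on $\phi$, and it does so additively.

Let $L'/L$ be Galois with $W_{L'}\supset G^r$, and let $i'$ be the corresponding index for $L'$. Since $i$ exceeds all ramification breaks of $L'/L$, we have
$$N_{L'/L}(1+x)\equiv1+Tr_{L'/L}\,x\pmod{\mathfrak p_L^{i+1}},\qquad x\in\mathfrak p_{L'}^{i'}.$$
This follows from [S, V §§2–3], applied to successive cyclic extensions of prime degree. Thus $c(\chi_{L'})=c(\chi)$, and $z(\phi)$ is independent of $L$. Injectivity and equivariance are now clear.

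To prove the formula we may enlarge $K$ by a tame extension. Irreducible representations of the pro-$p$ group $P$ are monomial. By (1.3) we therefore reduce to the case $V=Ind_{L/K}\chi$, with $L/K$ totally wildly ramified and $V$ irreducible on $P$.

Some $G^r$ then acts on $V$ by a non-trivial $\phi\in X_r$. Consequently $G^r\subset W_L$, and $\chi$ extends $\phi$. Inductivity gives $c(V)=N_{L/K}c(\chi)$. This equals $z(\phi)^{[L:K]}$, because $W_K=PW_L$ and $P$ acts trivially on $T$. ∎

For distinct $\alpha,\beta\in\mathcal P$ we define an element of $T$ by
$$\langle\alpha,\beta\rangle=\prod_{r>0}\ \prod_{1\ne\phi\in X_r}z(\phi)^{m(\phi)},\qquad m(\phi)=\frac{\dim Hom_{G^r}(\beta\otimes\phi,\alpha)}{\dim\alpha\,\dim\beta}\in\mathbb Z[1/p].$$
This pairing is $W_F$-equivariant.

**Lemma 2.2.** *(a) If $\Delta(\alpha,\alpha')<\Delta(\alpha,\beta)$, then $\langle\alpha,\beta\rangle=\langle\alpha',\beta\rangle$.*

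*(b) Let $B$ be a ball of radius $r$, with stabilizer $W_{E'}$ in $W_F$. There are a line $\Lambda$ and a $W_{E'}$-equivariant map $y:B\to\Lambda$ such that*
$$y(\beta)-y(\beta')=\begin{cases}\langle\beta,\beta'\rangle&\text{if }\Delta(\beta,\beta')=r,\\0&\text{if }\Delta(\beta,\beta')<r.\end{cases}$$

We call $y$ a **coordinate** on $B$.

*Proof.* Only the indices $r\ge\Delta(\alpha,\beta)$ contribute to $\langle\alpha,\beta\rangle$. For these, $\alpha$ and $\alpha'$ are proportional on $G^r$. This proves (a).

For (b), fix $\alpha\in B$. Let $Y$ be the finite group of those $\phi\in X_r$ for which $\alpha\otimes\phi\cong\alpha$ on $G^r$. For $\beta\in B$, choose an eigencharacter $\phi_\beta$ of $G^r$ in $Hom_{G^{r+}}(\alpha,\beta)$. Since $\phi_\beta$ is $P$-invariant, $\beta$ is proportional to $\alpha\otimes\phi_\beta$ on $G^r$. Hence $\Delta(\beta,\beta')<r$ if and only if $\phi_\beta\phi_{\beta'}^{-1}\in Y$.

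Suppose $\Delta(\beta,\beta')=r$. The indices greater than $r$ contribute to $\langle\beta,\beta'\rangle$ an element $\kappa\in T$ that depends only on $B$. For $\phi\in X_r$, the exponent $m(\phi)$ vanishes outside the coset $\phi_\beta\phi_{\beta'}^{-1}Y$. On this coset it equals
$$m_0=\dim End_{G^r}(\alpha)/(\dim\alpha)^2,$$
which is an integral power of $p$ by Clifford's theorem. Therefore
$$\langle\beta,\beta'\rangle=\kappa\,A\big(z(\phi_\beta)-z(\phi_{\beta'})\big)^{m_0},\qquad A(Z)=\prod_{\phi\in Y}(Z+z(\phi)).$$
The polynomial $A$ is additive, with kernel $z(Y)$. So $y_0(\beta)=\kappa A(z(\phi_\beta))^{m_0}$ takes values in a line $\Lambda$ and has the required differences.

These differences are equivariant. Hence $g\mapsto gy_0(\beta)-y_0(g\beta)$ is a cocycle on $W_{E'}$ that does not depend on $\beta$. It is inflated from a finite tame Galois group $Gal(K/E')$ and has values in $\Lambda^{W_K}$. Such a cocycle is a coboundary: the inertia subgroup has order prime to $p$, and the additive form of Hilbert's Theorem 90 applies to the quotient. A translate of $y_0$ is therefore equivariant. ∎

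We next show that every value of a coordinate is attained, with control on the dimension.

Let $K/F$ be tame, let $D$ be a power of $p$, and let $J\ge1$ be an integer. Define $\mathcal X(K,D,J)$ to be the set of $W_K$-fixed elements of $\mathcal P$ whose dimension divides $D$ and whose slope is at most $J/D$. Slopes are taken here in the numbering of $K$.

**Lemma 2.3.** $|\mathcal X(K,D,J)|\ge q_K^J$.

*Proof.* Write $q=q_K$. Let $\mathcal D$ be a central division algebra of dimension $D^2$ over $K$, with prime element $\Pi$, and put $H=\mathcal O_{\mathcal D}^\times/(1+\mathfrak p_{\mathcal D}^{J+1})$.

The number of $\Pi$-invariant irreducible representations of $H$ equals the number of $H$-conjugacy classes in the coset $\Pi H$. This in turn is the average, over $x\in\Pi H$, of the order of the centralizer of $x$ in $H$. A lift of $x$ generates a totally ramified field of degree $D$. The units of that field centralize $x$, and their image in $H$ has order $(q-1)q^J$. So there are at least $(q-1)q^J$ invariant representations.

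Each of them extends to $\mathcal D^\times$. We obtain at least $(q-1)q^J$ classes, modulo unramified twist, of irreducible representations of $\mathcal D^\times$ of depth at most $J/D$ with no non-trivial unramified self-twist.

The Jacquet–Langlands and Langlands correspondences commute with twisting and preserve depth [ABPS]. Under them our representations correspond to Weil–Deligne representations $\sigma\otimes Sp(D/\dim\sigma)$. Here $\sigma$ is an irreducible representation of $W_K$ of slope at most $J/D$, with no non-trivial unramified self-twist.

Write $\sigma=Ind_{E/K}(\rho\otimes\zeta)$ as in (1.2). The absence of self-twists forces $\dim\zeta=1$ and $E/K$ to be totally ramified. Since $E/K$ is tame and its degree divides $D$, we have $E=K$. Thus $\sigma|_P\in\mathcal X(K,D,J)$.

Finally, each element of $\mathcal X(K,D,J)$ has only $q-1$ extensions to $W_K$, modulo unramified twist. ∎

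**Proposition 2.4.** *Let $B$ be a ball of radius $r$, with stabilizer $W_{E'}$ and coordinate $y:B\to\Lambda$. Suppose $B$ contains two elements at distance $r$ whose dimensions divide a power $D$ of $p$. Then for every $\lambda\in\Lambda$ there is $\beta\in B$ such that $y(\beta)=\lambda$, $\dim\beta$ divides $D$, and the stabilizer of $\beta$ in $W_F$ is the stabilizer of $\lambda$ in $W_{E'}$.*

*Proof.* Choose a tame Galois extension $K/F$ and an integer $J$ such that $W_K$ fixes $\lambda$ and $\mathcal X=\mathcal X(K,D,J)$ contains the two given elements. The set $\mathcal X$ is stable under $W_F$.

We use the following results of Bushnell and Henniart.

- The Langlands correspondence attaches to each $\alpha\in\mathcal X$ an endo-class $\Theta_\alpha$ over $K$, totally ramified of degree $\dim\alpha$. The map $\alpha\mapsto\Theta_\alpha$ is injective [BH1, §6].
- Endo-classes carry an ultrametric $\mathbb A$. The distance between two of them is at most the larger of their slopes. It lies in $e^{-1}\mathbb Z$ if both are realized on a hereditary order of period $e$ [BH2, 5.1].
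- For fixed $\alpha$, the distance $\mathbb A(\Theta_\alpha,\Theta_\beta)$ is a strictly increasing function of $\Delta(\alpha,\beta)$ [BH2, §6].

All the $\Theta_\alpha$ are realized on the hereditary order of period $D$ in $M_D(K)$. Thus $\mathbb A$ takes its values on $\mathcal X$ in $\{0,1/D,\dots,J/D\}$. Let $R_i$ be the equivalence relation $\mathbb A\le i/D$ on $\mathcal X$. Then $R_0$ is equality, and $R_J$ has a single class.

Consider an $R_i$-class that is not a single $R_{i-1}$-class. By the third property, it has the form $\mathcal X\cap B'$ for a ball $B'$, and its $R_{i-1}$-classes are the fibres of a coordinate $y':B'\to\Lambda'$. By equivariance, $y'$ maps $\mathcal X\cap B'$ into $(\Lambda')^{W_K}$, which has at most $q_K$ elements.

So every $R_i$-class splits into at most $q_K$ classes for $R_{i-1}$, and $|\mathcal X|\le q_K^J$. Lemma 2.3 forces equality at every stage. We conclude:

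> $(*)$ If $B'$ is a ball of radius $r'$ containing two elements of $\mathcal X$ at distance $r'$, then $y'(\mathcal X\cap B')=(\Lambda')^{W_K}$.

In particular, some $\beta\in\mathcal X\cap B$ has $y(\beta)=\lambda$. Let $\Gamma$ be the stabilizer of $\lambda$ in $W_{E'}$. Among such $\beta$, choose one whose $\Gamma$-orbit has the least diameter $r'$. Then $r'<r$.

Suppose $r'>0$. The ball $B'$ of radius $r'$ about $\beta$ is $\Gamma$-stable. By $(*)$ it contains some $\beta'\in\mathcal X$ with $y'(\beta')=0$. All $\Gamma$-conjugates of $\beta'$ have coordinate $0$, so their mutual distances are less than $r'$. Since $y(\beta')=\lambda$, this contradicts the choice of $\beta$.

Hence $\Gamma$ fixes $\beta$. Conversely, an element of $W_F$ that fixes $\beta$ preserves $B$ and fixes $\lambda$. ∎

**Proposition 2.5.** *Let $p$ be odd, and let $\alpha,E,\rho$ be as in (1.2), with $d(\alpha)$ dividing $n$. Let $\eta$ be a tame character of $E^\times$ with $\eta^2=1$ and $\eta|_{F^\times}=1$. Suppose that*
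$$\eta(c(\rho\otimes\tau_E))=1$$
*for every irreducible $\tau$ that does not contain $\check\alpha$ and has dimension in $S_n^+$. Then $\eta=1$.*

*Proof.* Since $p$ is odd, $\eta$ extends uniquely to a character $T_E\to\{\pm1\}$.

Let $\beta\in\mathcal P$ have $W_F$-orbit $O$, with $\alpha\notin O$. Apply the hypothesis to an irreducible $\tau$ that contains $\check\beta$ with multiplicity $t$. The dimensions of $\alpha$ and $\beta$ are odd, so Lemma 2.1 gives
$$\eta\Big(\prod_{\beta'\in O}\langle\alpha,\beta'\rangle\Big)^t=1\qquad\text{if }t\,d(\beta)\in S_n^+.\tag{2.5.1}$$

Assume $\eta\ne1$. For $r\ge0$, the group $\{g:\Delta(\alpha,g\alpha)\le r\}$ is the Weil group of a subfield of $E$. This subfield is $E$ for $r=0$ and is $F$ for large $r$. Take the least $r$ for which $\eta$ is trivial on it, and call it $E'$. Then $r>0$, and $\eta$ is non-trivial on the field $E''$ defined by
$$W_{E''}=\{g:\Delta(\alpha,g\alpha)<r\}.$$
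Let $e$ and $f$ be the ramification index and residue degree of $E''/E'$, and let $k'\subset k''$ be the residue fields. Put $D=\dim\alpha$ and $\mu=[E':F]D$. Then $\mu ef$ divides $n$.

Let $B$ be the ball of radius $r$ about $\alpha$, let $y:B\to\Lambda$ be a coordinate, and put $b=y(\alpha)$. The stabilizer of $b$ in $W_{E'}$ is $W_{E''}$. Hence $b\ne0$, and the inertia group of $E'$ acts on $\Lambda$ by a character of order $e$.

We may therefore write $b^e=xw$, with $w\in T_{E'}$ and $x\in\bar k^\times$. The map $\lambda\mapsto\lambda^e/w$ identifies the $W_{E'}$-orbits in $\Lambda\setminus\{0\}$ with the Frobenius orbits in $\bar k^\times$. In particular $k''=k'(x)$. The valuation of $b$ has order $e$ modulo the valuations of $T_{E'}$, so
$$T_{E''}\text{ is generated by }T_{E'},\ b\text{ and }(k'')^\times.\tag{2.5.2}$$

The ball $B$ contains a conjugate of $\alpha$ at distance $r$ from $\alpha$, so Proposition 2.4 applies. Let $\Omega\subset\Lambda$ be a $W_{E'}$-orbit that does not contain $b$. Take the element $\beta$ which that proposition attaches to a point of $\Omega$. Then $y$ maps $O\cap B$ bijectively onto $\Omega$, and $\mu|\Omega|$ is an odd multiple of $d(\beta)$.

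By Lemma 2.2(a), the product of the $\langle\alpha,\beta'\rangle$ over $\beta'\in O\setminus B$ is fixed by $W_{E'}$. It is therefore killed by $\eta$. Thus (2.5.1) yields
$$\eta\Big(\prod_{\lambda\in\Omega}(b-\lambda)\Big)^t=1\qquad\text{if }t\mu|\Omega|\in S_n^+.\tag{2.5.3}$$
If $ef$ is even, then $\mu\in S_n^+$, and the choice $\Omega=\{0\}$ gives $\eta(b)=1$.

Suppose first that $f$ is odd. Since $\eta$ is trivial on $(k')^\times$, it is trivial on $(k'')^\times$. By (2.5.2), $\eta(b)=-1$. But $\eta(b)^e=\eta(xw)=1$, so $e$ is even. This contradicts the preceding paragraph.

Suppose now that $f=2j$. Then $\eta(b)=1$, and hence $\eta(x)=1$. By (2.5.2), $\eta$ restricts to the quadratic character of $(k'')^\times$.

Let $k'_j$ be the extension of $k'$ of degree $j$, and let $Q$ be its cardinality. For $u\in k'_j$, let $g_u$ be the characteristic polynomial of $u$ over $k'$. We claim that $\eta(g_u(x))=1$.

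For $u=0$ this follows from $\eta(x)=1$. For $u\ne0$, apply (2.5.3) to the orbit corresponding to $u$, with $t=j/[k'(u):k']$. The $t$-th power of the product is $w^jg_u(x)$. Moreover $t\mu|\Omega|=\mu ej$ has the form $n/2h$, so it lies in $S_n^+$. This proves the claim.

Let $R$ be the minimal polynomial of $x$ over $k'$. It has even degree $2j$, so
$$N_{k''/k'}\,g_u(x)=N_{k'_j/k'}R(u).$$
By the claim, $R(u)$ is a non-zero square in $k'_j$ for every $u\in k'_j$. The smooth projective model of $Y^2=R(X)$ has genus $j-1$, and it thus has $2Q+2$ points over $k'_j$. Weil's bound gives $Q+1\le2(j-1)\sqrt Q$. Hence $3^{j/2}\le\sqrt Q<2(j-1)$, which is false for every $j\ge1$. ∎

## 3. Gauss sums.

Put $N_0(q)=5$ if $q$ is odd, $N_0(q)=6$ if $q\ge4$ is even, and $N_0(2)=18$.

**Proposition 3.1.** *Let $E$ be a $p$-adic field, and let $\xi_1,\xi_2$ be irreducible tame representations of $W_E$ of dimension $N\ge N_0(q_E)$, with the same determinant. Suppose $\epsilon(\xi_1\otimes\zeta)=\epsilon(\xi_2\otimes\zeta)$ for every irreducible tame $\zeta$ of dimension $j=[N/2]$. Then $\xi_1\cong\xi_2$.*

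*Proof.* Write $k=k_E$, $q=q_E$ and $Q=q^j$, and let $k_i$ be the extension of $k$ of degree $i$. Since the determinants agree, we may change the additive character. We assume that it induces a non-trivial character $\bar\psi$ of $k$.

Each $\xi_i$ is induced from a tame character of the unramified extension of degree $N$, and these two characters agree on $E^\times$. Let $\theta_i^{-1}$ be the corresponding regular characters of $k_N^\times$. It suffices to show that $\theta_1$ and $\theta_2$ are conjugate under Frobenius. Assume they are not.

Let $N_1$ and $N_2$ be the norms from $k_N\otimes_kk_j$ to $k_N$ and to $k_j$. For a character $\chi$ of $k_j^\times$, put
$$G_i(\chi)=\sum_{x\in(k_N\otimes k_j)^\times}\theta_i(N_1x)\,\chi(N_2x)\,\bar\psi(Tr\,x).$$
Since $\theta_i$ is regular and $j<N$, the multiplicative character is non-trivial on each field factor. Hence $|G_i(\chi)|^2=Q^N$.

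The hypothesis says that $G_1(\chi)=G_2(\chi)$ for regular $\chi$. Let $\nu$ be the number of non-regular $\chi$. The average $\Sigma$ of $G_1(\chi)\overline{G_2(\chi)}$ over all $\chi$ then satisfies
$$|\Sigma|\ge Q^N\Big(1-\frac{2\nu}{Q-1}\Big).$$

On the other hand, orthogonality gives
$$\Sigma=\sum_{N_2x=N_2x'}\theta_1(N_1x)\,\theta_2(N_1x')^{-1}\,\bar\psi(Tr(x-x')).$$
This is the sum of the traces of a rank one sheaf over the $k_j$-points of a $k$-torus of dimension $2N-1$. The torus splits over $k_N$. There the compactly supported cohomology is, up to shift, the stalk at $1$ of Katz's hypergeometric sheaf of type $(N,N)$, whose two lists of characters are the conjugates of $\theta_1$ and of $\theta_2$.

These lists are disjoint. They have the same product, because $\theta_1=\theta_2$ on $k^\times$. By [K, 8.4.2], the sheaf is a middle extension of rank $N$, pure of weight $2N-1$, and its local monodromy at $1$ is a unipotent pseudoreflection. By [D2, 1.8.4], the stalk at $1$ has $N-2$ Frobenius eigenvalues of weight $2N-1$ and one of weight $2N-2$. Weights are unaffected by finite extension of the ground field, so
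$$1-\frac{2\nu}{Q-1}\le\frac{N-2}{\sqrt Q}+\frac1Q.\tag{3.1.1}$$

We have $\nu\le\sum_{1\le i\le j/2}(q^i-1)\le2(\sqrt Q-1)$. Thus (3.1.1) implies $q^{j/2}<2j+4$. This is false for $q\ge3$, $j\ge5$, and for $q=2$, $j\ge9$.

For $j=2,3,4$ the left side of (3.1.1) is, respectively,
$$1-\frac2{q+1},\qquad1-\frac2{q^2+q+1},\qquad1-\frac2{q^2+1}.$$
It increases with $q$, while the right side decreases. So (3.1.1) also fails in the following ranges.

| $N$ | $q$ | left side at least | right side at most |
|---|---|---|---|
| $5$ | $\ge5$ | $2/3$ | $16/25$ |
| $6$ | $\ge3$ | $11/13$ | $0.81$ |
| $7$ | $\ge4$ | $19/21$ | $41/64$ |
| $8,9$ | $\ge3$ | $4/5$ | $64/81$ |

Only the cases $q=3$, $N\in\{5,7\}$ remain. They are treated in the Appendix. ∎

## 4. Characterization by epsilon factors of pairs.

We first construct pairs of representations that are separated by only one degree $m\le n/2$. In the next two lemmas $p$ is arbitrary.

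**Lemma 4.1.** *Let $L=F(\beta)$ have degree $n$, and let $\eta\ne1$ be a character of $L^\times/F^\times$. There are inequivalent $\sigma_1,\sigma_2\in\mathcal G_0(n,F)$ with the following property. For every irreducible $\tau$ of dimension $l<n$ there is a monic irreducible $f\in F[X]$, of degree dividing $l$, such that*
$$\delta(\tau)=\eta(f(\beta))^{l/\deg f}.$$

*Proof.* Let $\theta$ be a character of $L^\times$ with parameter $a\beta$, where $a\in F$ and $|a|$ is large. Put $\sigma_1=Ind_{L/F}\theta$ and $\sigma_2=Ind_{L/F}(\theta\eta)$.

The parameters of the conjugates of $\theta$ are far apart, while that of $\eta$ is fixed. By Mackey's formula, both $\sigma_i$ are irreducible, and an isomorphism between them would force $\theta=\theta\eta$.

Write $\tau=Ind_{K/F}(\tau_0\otimes\chi)$, with $\tau_0$ primitive and $\chi$ a character. By Jordan's theorem, the projective image of $\tau_0$ has order bounded in terms of $n$. A $p$-adic field has only finitely many extensions of bounded degree. So the pairs $(K,\tau_0)$ may be taken from a finite list that is independent of $a$.

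Write the parameter of $\chi$ as $-ac$, with $c\in K$, and decompose $L\otimes_FK$ into fields $M$. On each $M$, the character $\theta_M\chi_M$ has parameter $a(\beta-c)$. Since $[K:F]<n$, the element $\beta$ does not lie in the closed subset $K$ of $M$. The parameter $a(\beta-c)$ is therefore large, uniformly in $c$.

Mackey's formula and (1.4) now give
$$\delta(\tau)=\prod_M\eta\big(N_{M/L}(a(\beta-c))\big)^{\dim\tau_0}.$$
This is the stated formula, with $f$ the minimal polynomial of $c$. ∎

**Lemma 4.2.** *For each $m\in S_n$ there are inequivalent $\sigma_1,\sigma_2\in\mathcal G_0(n,F)$ such that $\delta(\tau)=1$ for every irreducible $\tau$ of dimension $l\le n/2$ with $l\ne m$.*

*Proof.* Write $m=dh$ and $n=dN$, with $h$ prime to $N$. Choose $u\ge2$ with $hu\equiv-1\pmod N$. Let $K=F(\gamma)$ be unramified of degree $d$, where $\gamma$ is a root of unity of order prime to $p$. Let $L=K(\varpi_L)$, where $\varpi_L^N$ is a uniformizer of $F$.

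Put $x=\varpi_L^u$ and $\beta=\gamma+x$. By Hensel's lemma $F(\beta)$ contains $K$, and so $F(\beta)=L$. We apply Lemma 4.1 with the following character $\eta$.

- If $m>n/4$, let $\eta$ be a non-trivial character of $L^\times/K^\times\varpi_L^{\mathbb Z}U_L^2\cong U^1_L/U^2_L$.
- If $m=n/4$, so that $N=4$, let $\eta$ be the unramified quadratic character.

In both cases $\eta$ is trivial on $K^\times U_L^2$.

Let $f$ be monic and irreducible over $F$, of degree dividing $l$, and factor it over $K$. If a factor $f_i$ has no root congruent to $\gamma$, then $f_i(\beta)\in f_i(\gamma)U_L^2$, and this is killed by $\eta$. We may therefore assume that $f$ has a root congruent to $\gamma$.

Then $f$ has $d$ conjugate factors over $K$, and exactly one of them, say $f_1$, has such roots. Thus $\eta(f(\beta))=\eta(g(x))$, where $g(X)=f_1(\gamma+X)$ is irreducible over $K$ of degree $l'=\deg f/d\le N/2$. The roots of $g$ have a common valuation. It differs from the valuation $u/N$ of $x$, because $l'<N$.

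Suppose $m=n/4$. If $l'=1$, then $\deg f=m$ and $l=2m$, so the exponent in Lemma 4.1 is $2$. If $l'=2$, then $v_L(g(x))$ is either $2u$ or a multiple of $4$. In both cases $\delta(\tau)=1$.

Suppose $m>n/4$ and $\eta(g(x))\ne1$. Then $g\ne X$. Put $t=Nv_K(g(0))-ul'$, a non-zero integer.

If $t>0$, write
$$g(x)=x^{l'}\Big(1+\sum_{i=1}^{l'}a_ix^{-i}\Big),\qquad a_i\in K,\quad v_L(a_ix^{-i})\ge it/l'.$$
Some term of the sum must have valuation $1$. For that term $iu\equiv-1\pmod N$, so $i=h$ and $0<ht\le l'$. But $ht\equiv-hul'\equiv l'\pmod N$. Hence $l'=ht$.

If $t<0$, expand $g(x)/g(0)$ in positive powers of $x$. The same argument gives $l'=(N-h)|t|$.

In either case $l$ is a multiple of $m$ or of $n-m$. Since $n/4<m\le n/2$ and $l\le n/2$, this forces $l=m$. ∎

We can now prove the main theorem.

**Theorem 4.3.** *Let $p$ be odd, $n\ge2$, and $S\subset\{1,\dots,[n/2]\}$. The following are equivalent.*

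*(a) $S$ contains every integer $m$ with $n/4\le m\le n/2$.*

*(b) If $\pi_1,\pi_2\in\mathcal A_0(n,F)$ satisfy $\epsilon(s,\pi_1\times\pi',\psi)=\epsilon(s,\pi_2\times\pi',\psi)$ for all $m\in S$ and all $\pi'\in\mathcal A_0(m,F)$, then $\pi_1\cong\pi_2$.*

*(c) The local Langlands correspondence is the only bijection $\Phi:\mathcal A_0(n,F)\to\mathcal G_0(n,F)$ such that*
$$\epsilon(s,\pi\times\pi',\psi)=\epsilon(s,\Phi(\pi)\otimes\sigma(\pi'),\psi)$$
*for all $\pi\in\mathcal A_0(n,F)$, $m\in S$ and $\pi'\in\mathcal A_0(m,F)$.*

*In particular, the local Langlands correspondence is the only family of bijections that extends class field theory and satisfies (0.1) whenever $2m\le n\le4m$.*

*Proof.* By (0.1), (b) implies (c). If (b) fails, exchanging the images of $\pi_1$ and $\pi_2$ shows that (c) fails. Lemma 4.2 shows that (b) implies (a). The last assertion follows from the equivalence by induction on $n$.

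It remains to prove that $S_n$-equivalent representations $\sigma_1,\sigma_2\in\mathcal G_0(n,F)$ are isomorphic. By Lemma 1.5 they have the same determinant.

*Step 1: $\sigma_1$ and $\sigma_2$ agree on $P$.*

Suppose first that one of them, say $\sigma_1$, contains some $\alpha\in\mathcal P$ with multiplicity $N\ge2$. Choose an irreducible $\tau$ containing $\check\alpha$ with multiplicity $[N/2]$. Then $\dim\tau\in S_n$. Neither $\sigma_i\otimes\tau$ has inertia invariants, so $\delta(\tau)=1$ implies that their Swan conductors are equal. This means that
$$\int_0^\infty\big(\dim Hom_{G^r}(\check\tau,\sigma_1)-\dim Hom_{G^r}(\check\tau,\sigma_2)\big)\,dr=0.$$
On each $G^r$, the representation $\check\tau$ is proportional to $\sigma_1$, while $\sigma_2$ is either isomorphic to $\sigma_1$ or disjoint from it. The integrand is zero in the first case and positive in the second. So $\sigma_1\cong\sigma_2$ on $G^r$ for arbitrarily small $r$, and hence on $P$.

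Suppose next that both $\sigma_i|_P$ are multiplicity free. Their constituents $\alpha$ have $d(\alpha)=n$, so no representation of $W_F$ of smaller dimension contains $\check\alpha$. By Lemma 1.6,
$$\delta(\tau)=\pm1\text{ whenever }\dim\tau\le n/2,\text{ and the sign depends only on }\tau|_P.\tag{4.3.1}$$
Here $\tau$ need not be irreducible.

We now reduce modulo $\ell=2$, which is allowed because $p$ is odd. Let $W$ be the ring of Witt vectors of $\bar{\mathbb F}_2$, and identify $\mathbb C$ with an algebraic closure of $W[1/2]$. Let $\pi_i$ correspond to $\sigma_i$. After a common unramified twist, the $\pi_i$ have central character of finite order. They then admit lattices over the ring of integers $\mathcal O$ of a finite extension of $W[1/2]$, and the reductions $\bar\pi_i$ are irreducible and generic [V].

We use the following results. Blocks are those of the category of smooth representations over $W$.

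1. The centre $Z$ of a block of $GL(m,F)$ is a reduced, flat $W$-algebra of finite type [Hel].
2. The parameters of the irreducible complex representations in a block all have the same restriction to $P$ [Da, §2.4].
3. For each block of $GL(m,F)$ there is a universal gamma factor $\gamma_i$ of $\pi_i$, a Laurent series with coefficients in $\mathcal O\otimes_WZ$. It specializes to the gamma factors of $\pi_i$ against the generic complex representations in the block. It also specializes to those of $\bar\pi_i$ against the *nilpotent lifts* in the block, which are deformations of generic representations over Artin local $\bar{\mathbb F}_2$-algebras [M1, M2].
4. Two irreducible generic $\bar{\mathbb F}_2$-representations of $GL(n,F)$ are isomorphic if they have the same gamma factors against all nilpotent lifts on $GL(m,F)$ for all $m\le n/2$ [M2].

Fix a block with $m\le n/2$. By (2) and (4.3.1), we have $\gamma_1=\pm\gamma_2$ at all complex points of $Z$, with a single sign. By (1), the identity holds over $\mathcal O\otimes_WZ$. The sign disappears in any $\bar{\mathbb F}_2$-algebra, so (3) and (4) give $\bar\pi_1\cong\bar\pi_2$. Thus $\pi_1$ and $\pi_2$ lie in the same block, and (2) gives $\sigma_1|_P\cong\sigma_2|_P$.

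*Step 2: the tame parts have the same determinant.*

By Step 1 and (1.2), we may write $\sigma_i=Ind_{E/F}(\rho\otimes\xi_i)$. Here $\rho$ extends some $\alpha\in\mathcal P$, and the $\xi_i$ are irreducible and tame, of dimension $N$. Put $d=d(\alpha)=n/N$ and $\eta=\det\xi_2/\det\xi_1$.

Since $\det\sigma_1=\det\sigma_2$, the character $\eta^{\dim\alpha}$ is trivial on $F^\times$. If $d=1$, this says that $\eta=1$. Assume $d\ge2$. For irreducible $\tau$ not containing $\check\alpha$, (1.3) gives
$$\delta(\tau)=\eta(c(\rho\otimes\tau_E)).\tag{4.3.2}$$
By Lemma 1.6, $\eta^2(c(\rho\otimes\tau_E))=1$ whenever $\dim\tau\le d/2$. By (1.3) again, the $d$-dimensional representations $Ind_{E/F}\rho$ and $Ind_{E/F}(\rho\otimes\eta^2)$ satisfy the hypothesis of Theorem 1.1. They are therefore isomorphic, and (1.2) gives $\eta^2=1$.

Since $\dim\alpha$ is odd, $\eta$ is trivial on $F^\times$. By Lemma 1.6, the quantity (4.3.2) equals $1$ whenever $\dim\tau\in S_n^+$. Proposition 2.5 now shows that $\eta=1$.

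*Step 3: $\xi_1\cong\xi_2$.*

For $N=1$ this is Step 2, so assume $N\ge2$. Let $\zeta$ be an irreducible tame representation of $W_E$, and put $\tau=Ind_{E/F}(\check\rho\otimes\zeta)$. Then $\rho\otimes\tau_E=\zeta\oplus V$, with $V^P=0$. By (1.3) and Step 2,
$$\delta(\tau)=\epsilon(\xi_1\otimes\zeta)/\epsilon(\xi_2\otimes\zeta).$$
This ratio is therefore $1$ whenever $N/4\le\dim\zeta\le N/2$.

If $N\ge5$, Proposition 3.1 applies. If $2\le N\le4$, the ratio is $1$ for all irreducible tame $\zeta$ of dimension at most $N/2$. For irreducible $\zeta$ that are not tame, it is $1$ by (1.3) and Step 2. Theorem 1.1, applied over $E$, completes the proof. ∎

## 5. Remarks on the dyadic case.

**Theorem 5.1.** *Let $p=2$ and $n\ge2$. Assertions (b) and (c) of Theorem 4.3 hold for $S=\{m:n/6<m\le n/2\}$ if $q_F\ge4$, and for $S=\{m:n/18<m\le n/2\}$ if $q_F=2$. They fail for every $S\subset\{1,\dots,[n/2]\}$ that does not contain $S_n$.*

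*Proof.* The last assertion is Lemma 4.2. For the first we follow the proof of Theorem 4.3. Since $S\cup S_n^+$ contains every $m\le n/2$, all the signs in Lemma 1.6 equal $1$.

If both $\sigma_i|_P$ are multiplicity free, Theorem 1.1 applies at once. Otherwise the conductor argument of Step 1 gives $\sigma_1|_P\cong\sigma_2|_P$.

In Step 2, the argument that gave $\eta^2=1$ now gives $\eta=1$ directly.

In Step 3, use Proposition 3.1 if $N\ge N_0(q_F)$. If $N<N_0(q_F)$, every multiple of $d=n/N$ up to $n/2$ lies in $S$, and Theorem 1.1 applies over $E$. ∎

We do not know whether $S_n$ itself suffices when $p=2$. In that case the signs of Lemma 1.6 are $p$-power roots of unity, and neither reduction modulo $2$ nor Proposition 2.5 is available. For $q_F\le4$ one would also need the finitely many cases with $N\ge5$ that Proposition 3.1 leaves out.

## Appendix. Proposition 3.1 for $q=3$ and $N=5,7$.

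We keep the notation of §3. Put $(M,m)=(121,8)$ if $N=5$, and $(M,m)=(1093,13)$ if $N=7$. Then $3^N-1=2M$, and the number $1093$ is prime.

Since $\theta_1(-1)=\theta_2(-1)$, we may twist both characters by the quadratic character if necessary, and assume that $\theta_i$ has order $M_i>1$ dividing $M$. The equality $G_1(\chi)=G_2(\chi)$ for regular $\chi$ is preserved by this twist.

Take $\chi$ of order $m$; it is regular. Then $G_i(\chi)$ is a Gauss sum over $k_{Nj}$, for a character corresponding to an element $a_i\in\mathbb Q/\mathbb Z$ of order $M_im$.

Let $B(x)$ be the fractional part of $x$ minus $\frac12$. Stickelberger's theorem [W, Ch. 6], applied to the Galois conjugates of the equation $G_1(\chi)=G_2(\chi)$, gives
$$\sum_{h\bmod Nj}B(3^hua_1)=\sum_{h\bmod Nj}B(3^hua_2),\qquad u\in(\mathbb Z/Mm)^\times.$$
For a Dirichlet character $\lambda$ modulo $Mm$, put $S_\lambda(a)=\sum_u\lambda(u)B(ua)$. It follows that
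$$S_\lambda(a_1)=S_\lambda(a_2)\qquad\text{if }\lambda(3)=1.\tag{A.1}$$

Suppose $\lambda$ is odd, with associated primitive character $\lambda_0$. Then $S_\lambda(a_i)=0$ unless the conductor of $\lambda$ divides $M_im$. If it does, $S_\lambda(a_i)$ is a non-zero multiple of
$$B_{1,\lambda_0}\prod_{\ell\mid M_im}(1-\lambda_0(\ell)),$$
and the generalized Bernoulli number $B_{1,\lambda_0}$ is non-zero [W, Ch. 4].

Let $\lambda'$ be a non-trivial character modulo $M$ with $\lambda'(3)=1$. We choose a character $\lambda''$ modulo $m$, with $\lambda''(3)=1$, such that $\lambda=\lambda'\lambda''$ is odd and the Euler factors above do not vanish.

- If $m=13$, take $\lambda''$ to be the quadratic character, which is even, or a quartic character, which is odd. Both are trivial at $3$.
- If $m=8$ and $\lambda'$ is even, take $\lambda''=\left(\frac{-2}{\cdot}\right)$.
- If $m=8$ and $\lambda'$ is odd, take $\lambda''=1$. Here $\lambda'(2)\ne1$, because $2$ is a primitive root modulo $121$.

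With this choice, $S_\lambda(a_i)\ne0$ if and only if the conductor of $\lambda'$ divides $M_i$.

We first deduce that $M_1=M_2$. For $M=1093$ this is automatic. For $M=121$, apply (A.1) with $\lambda'$ of order $11$. Such a character is primitive, and it is trivial at $3$ because $3$ has order $5$ modulo $121$.

Hence $a_2=wa_1$ for some $w$ prime to $M$ with $w\equiv1\pmod m$. Since $S_\lambda(a_2)=\lambda(w)^{-1}S_\lambda(a_1)$, equation (A.1) shows that $\lambda'(w)=1$ for every character $\lambda'$ modulo $M_1$ that is trivial at $3$. So $w$ is a power of $3$ modulo $M_1$, and $\theta_1$ and $\theta_2$ are conjugate. ∎

## References

[A] Adrian, M.: On the sharpness of the bound for the local converse theorem of $p$-adic $GL_N$, general $N$, arXiv:2303.08656.

[AHL] Adrian, M., M. Horzepa and D. C. Luo: Local converse theorems for $k$-middle supercuspidal representations of $p$-adic $GL(kn)$, arXiv:2610.24918.

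[ALST] Adrian, M., B. Liu, S. Stevens and G. K.-F. Tam: On the sharpness of the bound for the local converse theorem of $p$-adic $GL_{\rm prime}$, *Proc. Amer. Math. Soc. Ser. B* **5** (2018).

[AS] Adrian, M. and S. Stevens: On sharpness in local converse theorems for classical groups and $G_2$, arXiv:2509.22390.

[ABPS] Aubert, A.-M., P. Baum, R. Plymen and M. Solleveld: Depth and the local Langlands correspondence, in *Arbeitstagung Bonn 2013*, Progr. Math. **319** (2016).

[BH1] Bushnell, C. and G. Henniart: To an effective local Langlands correspondence, *Mem. Amer. Math. Soc.* **231** (2014).

[BH2] Bushnell, C. and G. Henniart: Higher ramification and the local Langlands correspondence, *Ann. of Math.* **185** (2017).

[Ch] Chai, J.: Bessel functions and local converse conjecture of Jacquet, *J. Eur. Math. Soc.* **21** (2019).

[Da] Dat, J.-F.: A functoriality principle for blocks of $p$-adic linear groups, *Contemp. Math.* **691** (2017); arXiv:1603.07238.

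[D1] Deligne, P.: Les constantes des équations fonctionnelles des fonctions $L$, *Lecture Notes in Math.* **349** (1973).

[D2] Deligne, P.: La conjecture de Weil II, *Publ. Math. I.H.E.S.* **52** (1980).

[DH] Deligne, P. and G. Henniart: Sur la variation, par torsion, des constantes locales d'équations fonctionnelles de fonctions $L$, *Invent. Math.* **64** (1981).

[H] Harris, M.: The local Langlands conjecture for $GL(n)$ over a $p$-adic field, $n<p$, *Invent. Math.* **134** (1998).

[HT] Harris, M. and R. Taylor: *The Geometry and Cohomology of Some Simple Shimura Varieties*, Annals of Math. Studies **151** (2001).

[Hei] Heiermann, V.: Sur l'espace des représentations irréductibles du groupe de Galois d'un corps local, *C. R. Acad. Sci. Paris* **323** (1996).

[Hel] Helm, D.: The Bernstein center of the category of smooth $W(k)[GL_n(F)]$-modules, *Forum Math. Sigma* **4** (2016).

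[He1] Henniart, G.: Caractérisation de la correspondance de Langlands locale par les facteurs $\epsilon$ de paires, *Invent. Math.* **113** (1993).

[He2] Henniart, G.: Une preuve simple des conjectures de Langlands pour $GL(n)$ sur un corps $p$-adique, *Invent. Math.* **139** (2000).

[JL] Jacquet, H. and B. Liu: On the local converse theorem for $p$-adic $GL_n$, *Amer. J. Math.* **140** (2018).

[JNS] Jiang, D., C. Nien and S. Stevens: Towards the Jacquet conjecture on the local converse problem for $p$-adic $GL_n$, *J. Eur. Math. Soc.* **17** (2015).

[K] Katz, N.: *Exponential Sums and Differential Equations*, Annals of Math. Studies **124** (1990).

[M1] Moss, G.: Gamma factors of pairs and a local converse theorem in families, *Int. Math. Res. Not.* (2016); arXiv:1412.3500.

[M2] Moss, G.: Characterizing the mod-$\ell$ local Langlands correspondence by nilpotent gamma factors, *Nagoya Math. J.* **244** (2021); arXiv:1905.13487.

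[NZ] Nien, C. and L. Zhang: Converse theorem of Gauss sums, with an appendix by Z. Yun, *J. Number Theory* **221** (2021).

[S] Serre, J.-P.: *Local Fields*, Graduate Texts in Math. **67** (1979).

[V] Vignéras, M.-F.: *Représentations $\ell$-modulaires d'un groupe réductif $p$-adique avec $\ell\ne p$*, Progr. Math. **137** (1996).

[W] Washington, L.: *Introduction to Cyclotomic Fields*, 2nd ed., Graduate Texts in Math. **83** (1997).
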